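\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\td}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Einstein manifolds from lattices of Schwarzschild bolts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 4$ we construct closed, simply connected Einstein manifolds of positive scalar curvature whose Betti numbers $b_2,\dots,b_{n-2}$ are all arbitrarily large. They are obtained by inserting a lattice of Euclidean Schwarzschild bolts in $S^3\times T^{n-3}$. The construction also gives Einstein metrics on infinitely many simply connected non-spin 5-manifolds, and closed Einstein 4-manifolds whose isometry group is one-dimensional.
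\end{abstract}
\maketitle

\section{Introduction}

A theorem of Gromov \cite{Gr} bounds the Betti numbers of a closed manifold of non-negative sectional curvature in terms of its dimension. Sha and Yang \cite{SY} showed, by performing many surgeries on a product, that there is no such bound for positive Ricci curvature. Much less is known when the metric is required to be \textbf{positive Einstein}, that is, $\Ric(g)=(n-1)g$.

K\"ahler examples cannot supply large Betti numbers, because Fano manifolds of a given dimension form a bounded family \cite{KMM}. Sasaki--Einstein metrics exist on connected sums of arbitrarily many copies of $S^2\times S^3$ \cite{Ko}. In dimension four, positive Einstein manifolds with unbounded $b_2$ were found only recently, by Ozuch \cite{Oz} and by Li and Sun \cite{LS}. The latter also classify the simply connected 4-manifolds that carry a $T^2$-invariant Einstein metric. To our knowledge the following questions about closed, simply connected, positive Einstein manifolds have remained open.
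\begin{enumerate}
\item Products of the examples above with spheres show that $b_j$ is unbounded in dimension $n$ for $2\le j\le n-2$, except when $(n,j)=(6,3)$. Is $b_3$ unbounded in dimension six? Can all of these Betti numbers be large at once, in every dimension, for a metric that is not a product?
\item Simply connected Sasaki--Einstein manifolds are spin. The non-spin 5-manifolds known to be Einstein are $SU(3)/SO(3)$ and the non-trivial bundle $S^2\tilde\times S^3$ \cite{HSY}. Are there infinitely many?
\item In dimension four, the known examples with a Killing field all admit an isometric $T^2$ action. Is there one with exactly one Killing field, up to scale?
\end{enumerate}
We answer all three questions affirmatively.

\begin{theorem}\label{mainA}
Let $n\geq 4$ and $d=n-3$. For every sufficiently large multiple $p$ of $d$ there is a closed, simply connected, positive Einstein $n$-manifold $(M,g)$ such that
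\[
b_j(M)\geq p^2/d-1\qquad(2\leq j\leq n-2).
\]
The identity component of its isometry group is a torus of dimension $d$, and $g$ is not a Riemannian product. For $n=4$ and $n=6$ respectively, $M$ is diffeomorphic to
\[
\#(p^2-1)(S^2\times S^2),\qquad \#(2p^2-4)(S^2\times S^4)\,\#\,(2p^2-3)(S^3\times S^3).
\]
\end{theorem}

\begin{theorem}\label{mainB}
For every sufficiently large multiple $p$ of $3$, the non-spin manifold $(S^2\tilde\times S^3)\,\#\,(2p^2-4)(S^2\times S^3)$ admits a positive Einstein metric.
\end{theorem}

For $n=4$ the novelty lies in the isometry group, and we make no claim that the underlying manifolds are new. The lower bound on $p$ is not effective.

We start from $S^3\times T^d$ with a very small torus, and replace the fibres over $p^2$ points of the Clifford torus by Schwarzschild bolts. From far away the bolts look like a thin shell of dust. Its weight is supported by the cosmological constant, so a balanced configuration exists.

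One step uses an equation of Baird and Kunduri \cite{BK}. They reduce a Ricci-flat 4-manifold along a Killing field $K$, encode the invariant (anti-)self-dual harmonic forms in a scalar equation on the three-dimensional orbit space, and evaluate integrals by localizing them at the nuts and bolts. Here the same scalar equation governs the static Einstein deformations of a bolt and shows that the bolt is rigid. The remaining obstructions are then computed as fluxes localized at the bolts.

Several other ideas are borrowed. The shell obeys Israel's junction conditions \cite{I1}, and approximating dust by a lattice of black holes goes back to Lindquist and Wheeler \cite{LW}. Placing small bubbles on a square lattice in the Clifford torus follows the doubling construction of Kapouleas and Yang \cite{KY} for minimal surfaces. Related gluing constructions for Einstein metrics are due to Anderson \cite{An}, Foscolo \cite{Fo} and Hintz \cite{Hi}.

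The argument is arranged as follows.
\begin{itemize}
\item[\S\ref{sM}] We define the manifolds and compute their homology.
\item[\S\ref{sS}] We prove that a bolt is rigid, using the scalar equation.
\item[\S\ref{sA}] We build a four-parameter family of approximate metrics.
\item[\S\ref{sL}] We invert the linearized equation modulo a four-dimensional space.
\item[\S\ref{sF}] We compute the obstruction as a flux and make it vanish.
\item[\S\ref{sI}] We determine the Killing fields of the resulting metric.
\end{itemize}
Two computations are deferred to appendices.
\begin{itemize}
\item[\S\ref{aD}] The diffeomorphism types in dimensions four and six.
\item[\S\ref{aC}] The curvature of the metric away from the shell.
\end{itemize}

\section{The manifolds and their homology}\label{sM}

Let $\mathfrak t$ be a Euclidean space of dimension $d=n-3$, spanned by unit vectors $v_j$, $j\in\Z/\ell$. We treat two cases together:
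\begin{itemize}
\item[(A)] $\ell=d$ and the $v_j$ are orthonormal;
\item[(B)] $d=2$, $\ell=3$ and $v_0+v_1+v_2=0$.
\end{itemize}
Let $L$ be the lattice generated by the $v_j$. Let $T=\mathfrak t/8\pi\mu L$, with flat metric $g_T$, where $\mu>0$ will be chosen in \S\ref{sA}. In both cases
\begin{equation}\label{frame}
\frac1\ell\sum_j v_j\otimes v_j=\frac1d\, g_T.
\end{equation}

On $S^3\subset\C^2$ put $\phi_i=\arg z_i$, and let $\Sigma=\{|z_1|=|z_2|\}$ be the Clifford torus. Let $p$ be a large multiple of $\ell$ and $k=p^2$. Give the point $(\phi_1,\phi_2)=\frac{2\pi}{p}(i_1,i_2)$ of $\Sigma$ the \emph{label} $i_1+i_2\in\Z/\ell$. Removing a small ball around each of these $k$ points leaves a manifold $X$. We form $M$ from $X\times T$ by collapsing, over each boundary sphere with label $j$, the circle generated by $v_j$. Then $M$ is a smooth closed $n$-manifold. The preimages $D_1,\dots,D_k\cong S^2\times T^{d-1}$ of the boundary spheres are the \emph{bolts}.

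The lattice is preserved by the translation group $(\Z/p)^2$ and by the Klein group $V$ generated by $(z_1,z_2)\mapsto(z_2,z_1)$ and $(z_1,z_2)\mapsto(\bar z_1,\bar z_2)$. Each of these maps changes the labels by $j\mapsto\pm j+c$. We lift it to $M$ using the orthogonal map of $\mathfrak t$ that permutes the $v_j$ in the same way. Let $G$ be the compact group generated by these lifts, by $T$, and by the sign changes $v_j\mapsto\pm v_j$, where the signs are independent in case (A) and equal in case (B). From now on \emph{invariant} means $G$-invariant. Note that $G$ is transitive on the bolts.

\begin{prop}\label{top}
The manifold $M$ is simply connected. In case {\rm(A)} its homology is torsion free and $b_j(M)\ge k/d-1$ for $2\le j\le n-2$. In case {\rm(B)} it is diffeomorphic to $(S^2\tilde\times S^3)\,\#\,(2k-4)(S^2\times S^3)$.
\end{prop}

\begin{proof}
Since $X$ is simply connected and the $v_j$ generate $L$, van Kampen's theorem gives $\pi_1(M)=0$.

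In case (A), give each circle factor of $T$ one 0-cell and one 1-cell. The cellular chain complex of $M$ splits, giving
\begin{equation}\label{split}
H_*(M)\cong\bigoplus_{J\subset\Z/\ell}H_{*-|J|}(X,\partial_JX),
\end{equation}
where $\partial_JX$ is the union of the boundary spheres with labels in $J$. These groups are free. For $J\neq\emptyset$ the group $H_1(X,\partial_JX)$ has rank $k|J|/d-1$, which proves the bound.

In case (B), $M$ is the union of $X\times T$ and $k$ copies of $S^2\times D^2\times S^1$. The Mayer--Vietoris sequence reduces to
\[
0\to H_2(X)\to H_2(M)\to\ker(\Z^k\to L)\to0,
\]
where $\Z^k\to L$ sends each bolt to its vector $v_j$. Hence $H_2(M)\cong\Z^{2k-3}$. Relative to a product framing, a spin structure on $X\times T$ is a homomorphism $L\to\Z/2$. It extends over a bolt with label $j$ exactly when it is non-zero on $v_j$. This cannot hold for all three labels, so $M$ is not spin. Barden's classification \cite{Ba} now identifies $M$.
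\end{proof}

\section{A scalar equation for deformations of a bolt}\label{sS}

The Euclidean Schwarzschild metric of mass one on $\R^2\times S^2$ is
\[
g_S=\lambda\,\td\tau^2+\lambda^{-1}\td r^2+r^2g_{S^2},\qquad\lambda=1-\frac2r,\qquad\tau\sim\tau+8\pi .
\]
Its Killing field $K=\partial_\tau$ has $|K|^2=\lambda$ and no twist. By \cite[\S3.2]{BK}, a $K$-invariant (anti-)self-dual form $\omega$ with $\iota_K\omega=\td\alpha$ is then harmonic precisely when $\Delta\alpha=\lambda^{-1}\langle\td\lambda,\td\alpha\rangle$. In coordinates this reads
\begin{equation}\label{scalar}
\lambda\,\partial_r^2(r\alpha)+r^{-2}\Delta_{S^2}(r\alpha)=0 .
\end{equation}
We show that \eqref{scalar} also controls the kernel of the Lichnerowicz Laplacian $\Delta_L$. The result is a linearized form of Israel's uniqueness theorem \cite{I2}; see \cite{AA} for a general rigidity theorem of this kind. We give a proof because we need it under a weak decay assumption. Let $O(2)$ act on $\R^2$, and let $V$ act on $S^2$ by the half-turns about three orthogonal axes.

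\begin{prop}\label{rigid}
Let $h$ be an $O(2)\times V$-invariant symmetric 2-tensor with $\Delta_Lh=0$ and $\int(|\nabla h|^2+r^{-2}|h|^2)<\infty$. Then $h=0$.
\end{prop}

\begin{proof}
Elliptic estimates on annuli give $|\nabla^lh|=O(r^{-1/2-l})$. Both $\tr h$ and $\dv h$ lie in the kernel of $\nabla^*\nabla$ and decay, so they vanish by the maximum principle. Thus $h$ solves the linearized Ricci-flat equation. We first show that it is a Lie derivative of $g_S$.

Smooth $O(2)$-invariant functions are smooth functions on $[2,\infty)\times S^2$. The vector field $Y_0=(h(K,K)/\lambda')\,\partial_r$ is smooth, because $h(K,K)$ vanishes at $r=2$ and $\lambda\partial_r=\nabla r$. The tensor $h-L_{Y_0}g_S$ has no $\tau\tau$ component and is $O(r^{1/2})$. Its mixed $r$--$S^2$ components are smooth up to $r=2$. Integrating them in $r$ gives a smooth vector field $Y_1$, tangent to the spheres, for which
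\[
h-L_{Y_0+Y_1}g_S=2\varphi\,\lambda^{-1}\td r^2+\dot\sigma,\qquad\varphi=O(r^{1/2}),
\]
where $\dot\sigma$ is a family of tensors on $S^2$. At $r=2$ an invariant tensor is a multiple of the metric on the normal plane, so $\varphi=0$ there.

Consider therefore the metric $N^2\td\tau^2+e^{2\varphi}N^{-2}\td r^2+\sigma$, with $N=\sqrt\lambda$ and $\sigma=r^2g_{S^2}+\dot\sigma$, and work to first order in $(\varphi,\dot\sigma)$. The equation $\Ric(K,K)=0$ says that $N$ is harmonic on the orbit space, that is,
\[
\partial_r\log\sqrt{\det\sigma}=2/r+\varphi' .
\]
The level sets of $r$ have unit normal $\nu=e^{-\varphi}N\partial_r$. Their mean curvature $H$ and second fundamental form $A$ therefore satisfy
\[
H=e^{-\varphi}\Big(N'+\frac{2N}r+N\varphi'\Big),\qquad
|A|^2=e^{-2\varphi}\Big(N'^2+\frac{N^2}2\Big(\frac2r+\varphi'\Big)^2\Big).
\]
Substituting in $0=-\Ric(\nu,\nu)=\nu(H)+|A|^2+\Delta_\sigma\varphi$ gives
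\[
\lambda\varphi''+r^{-2}\Delta_{S^2}\varphi=0.
\]
So $\alpha=\varphi/r$ solves \eqref{scalar}. It vanishes on the bolt and at infinity, and \eqref{scalar} has no zeroth order term in $\alpha$. By the maximum principle $\varphi=0$.

The Codazzi equation now says that the trace-free part of the second fundamental form of each sphere is divergence free. On $S^2$ this forces it to vanish. Hence $\dot\sigma=r^2\kappa$ with $\kappa$ independent of $r$. By the Gauss equation, $\kappa$ preserves the curvature of $g_{S^2}$ to first order, so it is a Lie derivative of $g_{S^2}$. Altogether $h=L_Yg_S$. By averaging we may take $Y$ to be $O(2)\times V$-invariant. Since $h$ is trace free and divergence free, $\nabla^*\nabla Y=0$.

Put $e(R)=\int_{r\le R}|\nabla Y|^2$. No non-zero Killing field of $\R^3$ is $V$-invariant. Korn's inequality on large annuli and the bound $|h|=O(r^{-1/2})$ therefore give $e(R)=O(R^2)$. On the other hand, $V$-invariance makes the Cartesian components of $Y$ have mean zero on each sphere. The first non-zero eigenvalue of $S^2$ is $2$, so
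\[
e(R)=\int_{r=R}\langle Y,\nabla_\nu Y\rangle\le\Big(\frac1{2\sqrt2}+o(1)\Big)R\,e'(R).
\]
If $e\not\equiv0$ this forces $e(R)\ge cR^{5/2}$ for large $R$, a contradiction. Hence $\nabla Y=0$ and $h=0$.
\end{proof}

\section{The approximate metrics}\label{sA}

\subsection{The two solid tori}
Put $\varsigma=(n-1)r/2$ and
\begin{equation}\label{ghat}
\hat g=\td r^2+a^2\td\phi^2+b^2g_{\R^{n-2}},\qquad b=(\cos\varsigma)^{2/(n-1)},\qquad a=\frac{2b\tan\varsigma}{n-1}.
\end{equation}
This planar Kottler metric is smooth at $r=0$ when $\phi$ has period $2\pi$, and $\Ric(\hat g)=(n-1)\hat g$. Let $f(r)$ be the smooth solution of $\Delta f=-2(n-1)f$ with $f(0)=1$. Define $\theta_*\in(0,\pi/4)$ and $m_*$ by
\begin{equation}\label{star}
\tan^2\theta_*=\frac{d+2}{3d+2}\le\frac35,\qquad m_*=2d\tan\theta_* .
\end{equation}
We use three facts about the region $0<\varsigma\le\theta_*$, which are checked in \S\ref{aC}.
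\begin{itemize}
\item[(F1)] The positive function $\cos2\varsigma$ satisfies $-\Delta\cos2\varsigma=2(n-1)^2\cos2\varsigma$.
\item[(F2)] The action $\mathring R$ of the curvature on symmetric 2-tensors, normalized by $\mathring R\hat g=\Ric$, satisfies $2\mathring R\le\frac85(n-1)^2$.
\item[(F3)] $f'<0$.
\end{itemize}

Let $t=(t_1,\dots,t_4)$ range over a small ball about $0\in\R^4$. Set $\theta=\theta_*+t_1$ and $m=m_*+t_2$. Identify the solid torus $\{|z_1|\le|z_2|\}$ with $\{\varsigma\le\theta\}$. On its product with $T$ define
\begin{align*}
\bar g&=e^{2t_4f}\big\{\td r^2+a^2(\td\phi_1+t_3\,\td\phi_2)^2+b^2(c_1\td\phi_2^2+c_2\,g_T)\big\},\\
\bar W&=(n-2)\,t_4\nabla f .
\end{align*}
The constants $c_1,c_2>0$ are chosen so that the metric induced on $\Sigma\times T$ has the form $c\,(\td\phi_1^2+2t_3\td\phi_1\td\phi_2+\td\phi_2^2)+g_T$. This expression is symmetric in $\phi_1$ and $\phi_2$. We can therefore extend $\bar g$ and $\bar W$ to the other solid torus by $(z_1,z_2)\mapsto(z_2,z_1)$, and $\bar g$ is continuous across $\Sigma$.

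The metric in braces is locally isometric to $\hat g$. The first variation of $\Ric-(n-1)g$ in the direction $2f\hat g$ is
\[
-(n-2)\nabla^2f-\big(\Delta f+2(n-1)f\big)\hat g=-(n-2)\nabla^2f.
\]
Hence on each side of $\Sigma$, with all derivatives,
\begin{equation}\label{outer}
\Ric(\bar g)-(n-1)\bar g+\tfrac12L_{\bar W}\bar g=O(t_4^2).
\end{equation}

Let $s$ be the signed distance to $\Sigma$, positive where $|z_1|<|z_2|$. Near $\Sigma$ we have $\bar g=\td s^2+\gamma(s)$ and $\bar W=w(s)\partial_s$. Choose multiples $x$ of $\phi_1+\phi_2$ and $y$ of $\phi_1-\phi_2$ with $\gamma(0)=\td x^2+\td y^2+g_T$. The group $V$ acts by the half-turns about the axes of $(x,y,s)$. Consequently no non-zero constant vector is invariant, and the invariant constant symmetric tensors form the space
\[
\mathcal E=\operatorname{span}\{\td x^2,\ \td y^2,\ \td s^2,\ g_T\}.
\]

Let $\kappa_a$ and $\kappa_b$ be the derivatives of $\log(e^{t_4f}a)$ and $\log(e^{t_4f}b)$ with respect to $s$ at $s=0+$, and let $w_0=w(0+)=-w(0-)$. The shape operators of $\Sigma$ on its two sides are $\kappa_b+(\kappa_a-\kappa_b)P_i$, where $P_i$ is the orthogonal projection onto $\partial_{\phi_i}$. The sum $P_1+P_2$ has eigenvalues $1\pm t_3$. Therefore
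\begin{equation}\label{jump}
\tfrac12\big(\gamma'(0+)-\gamma'(0-)\big)=(\kappa_a+\kappa_b)(\td x^2+\td y^2)+(\kappa_a-\kappa_b)t_3(\td x^2-\td y^2)+2\kappa_b\,g_T .
\end{equation}
When $t_4=0$ we have $w_0=0$ and
\begin{equation}\label{kappas}
\kappa_b=\tan\theta,\qquad\kappa_a=-\frac{d+2}2\cot\theta-\frac d2\tan\theta .
\end{equation}
By (F3), $\partial w_0/\partial t_4\ne0$ at $t=0$.

\subsection{Inserting the bolts}
Define $\delta$ and $\mu$ by
\begin{equation}\label{mass}
k\delta^2=\operatorname{Area}(\Sigma),\qquad4\pi\mu=m\delta^2 .
\end{equation}
Thus $\delta$ is comparable to the lattice spacing and to $1/p$, and $k\mu$ is comparable to $1$. Fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. First flatten the metric near $\Sigma$, by setting
\[
g_0=\td s^2+\gamma(s)+\chi(|s|/\delta)\big(\gamma(0)-\gamma(s)\big),\qquad W_0=\big(1-\chi(|s|/\delta)\big)\bar W .
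\]
Next let $\xi\in\R^3$ be the coordinates $(x,y,s)$ centred at a lattice point with label $j$. Write $g_T=\td\tau^2+g_\perp$, where $\td\tau$ is dual to $v_j$. On $\mu/2\le|\xi|\le\delta/4$ redefine
\begin{equation}\label{bolt}
g_0=\Big(\frac{1-\psi}{1+\psi}\Big)^2\td\tau^2+(1+\psi)^4|\td\xi|^2+g_\perp,\qquad\psi=\chi\Big(\frac{8|\xi|}\delta\Big)\frac\mu{2|\xi|}.
\end{equation}
For $|\xi|\le\delta/8$ this is locally the product of a flat factor with the Schwarzschild metric of mass $\mu$, in isotropic coordinates. The flow of $v_j$ has period $8\pi\mu$, so the metric closes up smoothly at $|\xi|=\mu/2$. We obtain a smooth invariant metric $g_0$ and a smooth invariant vector field $W_0$ on $M$.

In what follows $C$ and $c$ denote positive constants independent of $p$ and $t$. We take the ball of parameters small and $p$ large without further comment. Let $\rho$ be a smooth invariant function comparable to $\mu+\operatorname{dist}(\cdot,\bigcup D_i)$, with $|\nabla^l\rho|\le C_l\rho^{1-l}$. Put
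\[
\Phi_0=\Ric(g_0)-(n-1)g_0+\tfrac12L_{W_0}g_0 .
\]
In the \emph{layer} $\{|s|\le2\delta\}$ we have $\rho\le C\delta$. The formulas above give
\begin{equation}\label{bounds}
\rho^l|\nabla^l\Rm|\le C_l(\mu\rho^{-3}+\delta^{-1}),\qquad\rho^l|\nabla^l\Phi_0|\le C_l\delta^{-1}\qquad\text{in the layer.}
\end{equation}
Outside the layer $g_0=\bar g$ and \eqref{outer} applies. Everywhere $\rho^l|\nabla^lW_0|\le C_l|t|$.

\section{Linear estimates}\label{sL}

We integrate with respect to $\td v=\td\mathrm{Vol}(g_0)/\mathrm{Vol}(T)$. The layer then has volume comparable to $\delta$. For invariant tensors set
\[
\|u\|_l^2=\sum_{i\le l}\int_M\rho^{2i-2}|\nabla^iu|^2\,\td v .
\]
From \eqref{outer} and \eqref{bounds},
\begin{equation}\label{error}
\|\rho^2\Phi_0\|_3\le C(\delta^{1/2}+|t|^2).
\end{equation}

Cover $M$, with bounded overlap, by $T$-orbits $B_i$ of balls of radius $c\rho_i$, where $\rho_i$ is the value of $\rho$ at the centre. After rescaling by $\rho_i^{-1}$ and unwrapping the short directions of $T$, these have uniformly bounded geometry. An invariant tensor depends on at most four variables there. Let $H^l(B_i)$ denote the resulting scale-invariant Sobolev norm. Then $\|u\|_l^2$ is comparable to $\sum_i\rho_i\|u\|^2_{H^l(B_i)}$.

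Each $B_i$ has at least $c\max(\rho_i,\delta)^{-2}$ disjoint translates under $G$. Also $\max(\rho_i,\delta)^2\le C\rho_i$, because $\delta^2\le C\mu$. It follows that
\begin{equation}\label{sup}
\sup_i\|u\|_{H^l(B_i)}\le C\|u\|_l .
\end{equation}
In particular $|u|+\rho|\nabla u|\le C\|u\|_5$.

Fix an even, non-negative bump function $\eta_0$ of integral one, supported in $\{\frac12<|s|<1\}$. Put $\eta=\delta^{-1}\eta_0(s/\delta)$. The metric is flat on the support of $\eta$, so we can define the \emph{mean} of a tensor $u$ as $\int\eta u\,\td v$, computed componentwise. The mean of an invariant vector field is zero. The mean of an invariant symmetric 2-tensor lies in $\mathcal E$.

\begin{lemma}\label{hardy}
If $u$ is an invariant vector field or symmetric 2-tensor of mean zero, then
\[
\int\rho^{-2}|u|^2\td v\le C\int|\nabla u|^2\td v,\qquad\tfrac{15}8(n-1)^2\int|u|^2\td v\le\int|\nabla u|^2\td v .
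\]
\end{lemma}

\begin{proof}
Let $\Omega$ be the layer with the balls $|\xi|<\delta/16$ removed. The components of $u$ are periodic under $\ell$ times the lattice. After dividing by these periods and rescaling by $\delta^{-1}$, the set $\Omega/T$ is a connected domain of uniformly controlled shape. The Christoffel symbols of $g_0$ are $O(1)$ on $\Omega$. Poincar\'e's inequality for the components of $u$ therefore gives
\[
\delta^{-2}\int_\Omega|u|^2\le C\int_\Omega|\nabla u|^2.
\]

We extend this bound by applying scalar inequalities to $|u|$ times a cutoff whose gradient is supported in $\Omega$. Near a bolt, let $r$ be the Schwarzschild area radius. For compactly supported $U$, integration by parts gives
\[
\int_{2\mu}^\infty U^2\td r\le4\int_{2\mu}^\infty(r-2\mu)^2U'^2\,\td r\le 4\int_{2\mu}^\infty\Big(1-\frac{2\mu}r\Big)U'^2\,r^2\td r,
\]
which is the required inequality there. In a fixed collar of $\Sigma$ outside the layer, $\rho$ is comparable to $|s|$ and we use Hardy's inequality along the $s$-lines. The rest of each solid torus is covered by Poincar\'e's inequality. This proves the first estimate.

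By (F1), a $T$-invariant function vanishing near $\Sigma$ satisfies $\int|\nabla U|^2\ge2(n-1)^2\int U^2$ for $\bar g$ when $t=0$. For small $t$ the same holds with $\frac{19}{10}$ in place of $2$. Take $U=\zeta|u|$, where $\zeta$ is a logarithmic cutoff equal to $0$ for $|s|\le\epsilon^2$ and to $1$ for $|s|\ge\epsilon$. If $2\delta<\epsilon^2$, the first estimate gives
\[
\|\nabla U\|_{L^2}\le(1+C/|\log\epsilon|)\|\nabla u\|_{L^2},\qquad\|(1-\zeta)u\|_{L^2}\le C\epsilon\|\nabla u\|_{L^2}.
\]
Fixing $\epsilon$ small proves the second estimate.
\end{proof}

Write $\mathcal L=\Delta_L-2(n-1)=\nabla^*\nabla-\mathcal R$ for the metric $g_0$. Here $\mathcal R$ is a symmetric endomorphism, which equals $2\mathring R$ wherever $\Ric(g_0)=(n-1)g_0$.

\begin{prop}\label{linear}
For every invariant symmetric 2-tensor $F$ with $\|\rho^2F\|_3<\infty$ there are a unique invariant $h$ of mean zero and a unique $E\in\mathcal E$ such that $\mathcal Lh=F+\eta E$. Moreover $\|h\|_5\le C\|\rho^2F\|_3$.
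\end{prop}

\begin{proof}
Let $\mathcal H$ be the space of invariant tensors of mean zero, with the norm $\|\cdot\|_1$. By \eqref{bounds}, the symmetric form
\[
\mathcal B(h,h')=\int\big(\langle\nabla h,\nabla h'\rangle-\langle\mathcal Rh,h'\rangle\big)\td v
\]
is uniformly bounded for this norm. Outside the layer, (F2) gives $\mathcal R\le\frac74(n-1)^2$ for small $t$. In the layer, $|\mathcal R|\le C(\mu/\rho+\delta)\rho^{-2}$. Since $\frac74<\frac{15}8$, Lemma \ref{hardy} provides a fixed $R$ such that
\begin{equation}\label{coercive}
\mathcal B(h,h)\ge c\|h\|_1^2-C\int_{\rho\le R\mu}\rho^{-2}|h|^2\td v\qquad(h\in\mathcal H).
\end{equation}

We claim that the functional $\mathcal B(h,\cdot)$ on $\mathcal H$ has norm at least $c\|h\|_1$. Otherwise there is a sequence $p\to\infty$, with parameters $t_p$ and tensors $h_p$, such that $\|h_p\|_1=1$ and $\mathcal B(h_p,\cdot)\to0$. Rescale $g_0$ and $h_p$ by $\mu^{-2}$ near the bolt at $\phi_1=\phi_2=0$. Since $k\mu$ is comparable to $1$, the rescaled integrals of $|\nabla h_p|^2+r^{-2}|h_p|^2$ over $\{|\xi|\le\delta/8\}$ are bounded. A subsequence converges weakly to a tensor $h_\infty$ on the product of $g_S$ with $\R^{d-1}$. The limit is invariant under the stabilizer of the bolt, and the same integral is finite for it.

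Take a test tensor that is invariant under this stabilizer and supported in a bounded range of $r$. Copying it to all $k$ bolts gives a bounded sequence in $\mathcal H$. Hence $\Delta_Lh_\infty=0$. The components of $h_\infty$ with an index in $\R^{d-1}$ are decaying functions and 1-forms in the kernel of $\nabla^*\nabla$, so they vanish. The remaining component is $O(2)\times V$-invariant, and vanishes by Proposition \ref{rigid}. By Rellich's theorem the last term of \eqref{coercive} tends to zero for $h=h_p$. This contradicts $\mathcal B(h_p,h_p)\to0$ and proves the claim.

As $\mathcal B$ is symmetric, there is a unique $h\in\mathcal H$ with $\mathcal B(h,h')=\int\langle F,h'\rangle\td v$ for all $h'\in\mathcal H$. It satisfies $\|h\|_1\le C\|\rho F\|_{L^2}$. The invariant distribution $\mathcal Lh-F$ annihilates $\mathcal H$, so it equals $\eta E$ for some $E\in\mathcal E$. Now pair the equation with $\delta\eta E$, whose norm $\|\cdot\|_1$ is at most $C\delta^{-1/2}|E|$. This gives $|E|\le C\delta^{-1/2}\|\rho F\|_{L^2}$, and so
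\[
\|\rho^2\eta E\|_3\le C\delta^{1/2}|E|\le C\|\rho F\|_{L^2}.
\]
Summing the elliptic estimates on the sets $B_i$ bounds $\|h\|_5$.
\end{proof}

\section{Flux integrals and the Einstein equation}\label{sF}

\subsection{Reduction to four equations}
For $g=g_0+h$ we use DeTurck's gauge \cite{DT}, shifted by $W_0$:
\begin{gather*}
W^i=W_0^i-g^{jl}\big(\Gamma(g)^i_{jl}-\Gamma(g_0)^i_{jl}\big),\\
\Phi(h)=\Ric(g)-(n-1)g+\tfrac12L_Wg .
\end{gather*}
This is a quasilinear elliptic operator, and
\begin{equation}\label{expand}
\Phi(h)=\Phi_0+\tfrac12\mathcal Lh+\tfrac12L_{W_0}h+Q(h).
\end{equation}
The remainder $Q(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with coefficients depending smoothly on $h$. We have $\|\rho^2L_{W_0}h\|_3\le C|t|\,\|h\|_5$. Since $H^3$ is an algebra in four variables, \eqref{sup} gives, for small $h$ and $h'$,
\[
\|\rho^2(Q(h)-Q(h'))\|_3\le C(\|h\|_5+\|h'\|_5)\|h-h'\|_5 .
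\]
By Proposition \ref{linear}, \eqref{error} and the contraction mapping theorem, for each $t$ there is a unique small invariant $h$ of mean zero with
\begin{equation}\label{reduced}
\Phi(h)=\eta E(t),\qquad E(t)\in\mathcal E,\qquad\|h\|_5\le C(\delta^{1/2}+|t|^2).
\end{equation}
Elliptic regularity shows that $h$ is smooth. For fixed $p$ the data form a smooth family in $t$, which we may trivialize equivariantly. Hence $E(t)$ is continuous.

\subsection{The obstruction}
Define $J(t)=J_x\td x^2+J_y\td y^2+J_s\td s^2+J_Tg_T$ by
\begin{equation}\label{J}
\begin{aligned}
J_x&=-m-\kappa_a-\kappa_b-(\kappa_a-\kappa_b)t_3,\\
J_y&=-m-\kappa_a-\kappa_b+(\kappa_a-\kappa_b)t_3,\\
J_s&=-m-2\kappa_a-2(d+1)\kappa_b+2w_0,\\
J_T&=m/d-2\kappa_b .
\end{aligned}
\end{equation}
This is a smooth function of $t$, and it does not depend on $p$.

\begin{lemma}\label{flux}
$E(t)=J(t)+O(\delta^{1/2}+|t|^2)$.
\end{lemma}

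\begin{proof}
Let $E'\in\mathcal E$ have unit norm and put $\Psi=\zeta E'$. Here the invariant cutoff $\zeta$ is supported in a fixed collar of $\Sigma$ and vanishes for $|\xi|\le\mu$. It equals $1$ on a smaller fixed collar, outside the balls $|\xi|\le2\mu$. Then
\[
|\nabla\Psi|+\rho|\mathcal R\Psi|\le C(\mu\rho^{-2}+1).
\]
The right side is bounded in $L^2$, because $k\mu^2\int_\mu^\infty\rho^{-2}\td\rho=k\mu$. Pair \eqref{reduced} with $\Psi$ and use \eqref{expand}. The terms linear in $h$ contribute $O(\|h\|_1)$, and $\int|Q(h)|\td v\le C\|h\|_2^2$. Therefore
\[
\operatorname{Area}(\Sigma)\langle E(t),E'\rangle=\int\langle\Phi_0,\Psi\rangle\td v+O(\delta^{1/2}+|t|^2).
\]
The exterior of the layer contributes $O(|t|^2)$ to the integral. Terms that are bounded in the layer contribute $O(\delta)$. Only two contributions remain.

The first comes from $\delta\le|s|\le2\delta$. Write $g_0=\td s^2+\gamma_0(s)$ there. Up to bounded terms,
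\[
\Phi_0=-\tfrac12\gamma_0''+\Big(-\tfrac12\tr\gamma_0''+\big((1-\chi)w\big)'\Big)\td s^2 .
\]
By \eqref{jump}, its integral in $s$ gives the terms of \eqref{J} that do not involve $m$, up to $O(\delta)$.

The second comes from the annuli $\delta/8\le|\xi|\le\delta/4$, where $\psi=O(\delta)$. Linearizing \eqref{bolt} in $\psi$ gives
\[
\Phi_0=2\Delta\psi\,(\td\tau^2-|\td\xi|^2)+O(1).
\]
By the divergence theorem, the integral of $2\Delta\psi$ over the annulus equals the flux $4\pi\mu$ of the enclosed bolt. We sum over the bolts, using \eqref{frame} and \eqref{mass}. The total per unit area of $\Sigma$ is
\[
m\big(g_T/d-\td x^2-\td y^2-\td s^2\big)+O(\delta),
\]
which supplies the remaining terms of \eqref{J}.
\end{proof}

\begin{lemma}\label{balance}
$J(0)=0$, and the derivative $\td J(0)$ is invertible.
\end{lemma}

\begin{proof}
The following combinations are linear coordinates on $\mathcal E$:
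\begin{align*}
J_s-J_x-J_y-d\,J_T&=2w_0,& J_y-J_x&=2(\kappa_a-\kappa_b)t_3,\\
-d\,J_T-\tfrac12(J_x+J_y)&=\kappa_a+(2d+1)\kappa_b,& J_T&=m/d-2\kappa_b .
\end{align*}
By \eqref{kappas}, when $t_4=0$ the third equals $\frac{3d+2}2\tan\theta-\frac{d+2}2\cot\theta$. So all four vanish at $t=0$, by \eqref{star}. With the variables in the order $t_4,t_3,t_1,t_2$, the Jacobian is triangular. Its diagonal entries are non-zero because $\partial w_0/\partial t_4\neq0$, because $\kappa_a\ne\kappa_b$, and because the third expression has positive derivative in $\theta$.
\end{proof}

\begin{remark}
The equations $J_x=J_y=J_T=0$ are Israel's conditions \cite{I1} for a static shell of dust. For a Killing field $K$ of an Einstein metric, $\td\star\td K$ is a constant multiple of $\star K$. The equation $J_T=0$ expresses the resulting balance between the flux of $\td K$ through the bolts and its source in the two solid tori.
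\end{remark}

\subsection{Removing the gauge term}

\begin{prop}\label{exist}
In both cases {\rm(A)} and {\rm(B)}, for every sufficiently large multiple $p$ of $\ell$, the manifold $M$ carries an invariant metric $g$ with $\Ric(g)=(n-1)g$.
\end{prop}

\begin{proof}
By Lemmas \ref{flux} and \ref{balance}, the continuous map $t\mapsto t-\td J(0)^{-1}E(t)$ is $O(\delta^{1/2}+|t|^2)$. For a large fixed $C$ and small $\delta$, it maps the ball $|t|\le C\delta^{1/2}$ to itself. Brouwer's theorem gives a parameter $t$ in this ball with $E(t)=0$. For this parameter,
\begin{equation}\label{soliton}
\Ric(g)+\tfrac12L_Wg=(n-1)g,\qquad|h|+\rho|\nabla h|+\rho|W|\le C\delta^{1/2}.
\end{equation}

It remains to show that $W=0$. The field $W$ is invariant, so Lemma \ref{hardy} applies to it. By the bounds in \eqref{soliton}, both inequalities of the lemma also hold for the metric $g$, with $(n-1)^2$ as the constant in the second. The contracted Bianchi identity applied to \eqref{soliton} gives $\nabla^*\nabla W=\Ric(W)$. Working with $g$ throughout, we find
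\begin{align*}
\int|\nabla W|^2&=(n-1)\int|W|^2-\int\langle\nabla_WW,W\rangle\\
&\le\frac1{n-1}\int|\nabla W|^2+\sup(\rho|W|)\,\|\nabla W\|_{L^2}\|\rho^{-1}W\|_{L^2}\\
&\le\Big(\frac1{n-1}+C\delta^{1/2}\Big)\int|\nabla W|^2 .
\end{align*}
For small $\delta$ this forces $\nabla W=0$, and then $W=0$.
\end{proof}

Theorem \ref{mainB} follows from Propositions \ref{top} and \ref{exist} in case (B).

\section{The isometry group}\label{sI}

The next proposition, together with Propositions \ref{top} and \ref{exist} in case (A) and \S\ref{aD}, completes the proof of Theorem \ref{mainA}.

\begin{prop}
Let $g$ be an invariant metric on $M$, with $p$ large. Then the identity component $I$ of its isometry group is $T$, and $g$ is not a Riemannian product.
\end{prop}

\begin{proof}
Let $Z$ be the centralizer of $T$ in $I$, which is connected. An element of $Z$ acting trivially on $X=M/T$ is a gauge transformation. It preserves the horizontal distribution, so it is constant and lies in $T$. Thus $Z/T$ acts effectively by isometries on $X$, and hence on each boundary sphere. If it is non-trivial, it is $SO(3)$ or a circle.

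In the first case $X$ has cohomogeneity one, and so has at most two boundary components. In the second case, cap off the boundary spheres to obtain a circle action on $S^3$. By Smith theory \cite{Br}, its fixed set is a single circle, which crosses each of the $k$ balls along a diameter. This gives a cyclic ordering of the bolts, up to reversal, that is preserved by every isometry normalizing $T$. The group $(\Z/p)^2$ permutes the bolts freely, so it would embed in a dihedral group. This is impossible for $p\ge3$. Hence $Z=T$, and $T$ is a maximal torus of $I$.

If $I\ne T$, some $u\in I$ normalizes $T$ and acts non-trivially on $\mathfrak t$. Since $I$ is connected, $u$ acts trivially on homology. The map $H_2(M)\to H_2(X)$ is onto, so $u$ preserves each boundary sphere of $X$. Therefore $uv_j=\epsilon_jv_j$ with $\epsilon_j=\pm1$. Orient the normal bundle of a bolt $D_i$ with label $j$ by $v_j$. Its Thom class satisfies $u^*[D_i]=\epsilon_j[D_i]$. Now take an arc in $X$ from this bolt to another with the same label. The circle generated by $v_j$ sweeps out a 2-sphere over the arc, which meets $D_i$ transversely in one point. So $[D_i]\ne0$ in real cohomology, and $\epsilon_j=1$ for all $j$. This contradiction shows that $I=T$.

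Finally, a Riemannian splitting of $M$ into two factors would split $I=T$. Then $X$ would be the product of an interval with a surface, and would have at most two boundary components.
\end{proof}

\appendix

\section{Diffeomorphism types in dimensions four and six}\label{aD}

We work in case (A). When $n=4$ we have $M=\partial(X\times D^2)$. The manifold $X$ is a boundary connected sum of $k-1$ copies of $S^2\times[0,1]$. So $X\times D^2$ is a boundary connected sum of $k-1$ copies of $S^2\times D^3$, and $M\cong\#(k-1)(S^2\times S^2)$.

Now let $n=6$. Choose smooth functions $f_j$ on $S^3$ that are negative exactly on the balls with label $j$ and have $0$ as a regular value. Then
\[
M\cong\{(q,\zeta)\in S^3\times\C^3:|\zeta_j|^2=f_j(q)\text{ for all }j\}.
\]
Hence $M$ is stably parallelizable, so $w_2=0$ and $p_1=0$. By \eqref{split}, $b_2=2k-4$ and $b_3=4k-6$. The same splitting gives $H^2(M)=H^2(X)\oplus A_0\oplus A_1\oplus A_2$, where $A_j$ is spanned by the Thom classes of the bolts with label $j$.

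The reflection $v_j\mapsto-v_j$ reverses the orientation of $M$. It acts by $-1$ on $A_j$ and trivially on the other summands. A non-zero triple product of classes from these summands must therefore have one factor in each $A_j$. Such products vanish, because distinct bolts are disjoint. So the cubic form on $H^2(M)$ is zero, and Wall's classification \cite{Wa} gives
\[
M\cong\#(2k-4)(S^2\times S^4)\,\#\,(2k-3)(S^3\times S^3).
\]

\section{Curvature of the outer metric}\label{aC}

For the metric \eqref{ghat},
\[
\frac{b'}b=-\tan\varsigma,\qquad\frac{a'}a=\frac{n-1}2\cot\varsigma+\frac{n-3}2\tan\varsigma .
\]
The curvature operator is diagonal on the coordinate planes. Using the indices $r$, $a$, $b$ for the three factors of \eqref{ghat}, the sectional curvatures are
\begin{gather*}
K_{bb}=-\tan^2\varsigma,\qquad K_{rb}=K_{ab}=\frac{n-1}2+\frac{n-3}2\tan^2\varsigma,\\
K_{ra}=-\frac{(n-1)(n-4)}2-\frac{(n-2)(n-3)}2\tan^2\varsigma .
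\end{gather*}
Summing these gives $\Ric(\hat g)=(n-1)\hat g$. The eigenvalues of $\mathring R$ are
\[
n-1,\quad-K_{ra},\quad-K_{bb},\quad-K_{rb},\quad K_{ra}+(n-3)K_{bb}-(n-1).
\]
When $\tan^2\varsigma\le\frac35$, each is at most $\frac45(n-1)^2$. This is (F2).

The volume density $ab^{n-2}$ is a multiple of $\sin2\varsigma$. On functions of $r$ we therefore have $\Delta U=(\sin2\varsigma)^{-1}(\sin2\varsigma\;U')'$. This gives (F1), since $2\theta_*<\pi/2$.

If $f$ vanished somewhere in $\varsigma\le\theta_*$, a subdomain would have the Dirichlet eigenvalue $2(n-1)<2(n-1)^2$, contradicting (F1). So $f>0$ there. Then $(\sin2\varsigma\;f')'<0$ for $0<\varsigma\le\theta_*$, which gives (F3).

\end{document}
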